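\documentclass[12pt,a4paper,leqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\LE}{\mathrm{LE}}

\begin{document}

\title{Uniform spanning trees of transitive graphs and self-intersections of Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all scaling limits of the uniform spanning tree on vertex-transitive graphs with $n$ vertices and degree $o(\sqrt n)$ that satisfy the bubble condition of Peres and Revelle. No assumption is made on the mixing time. The limits form a family of continuum random trees indexed by the flat tori of dimension at most three. Each is built by a line-breaking procedure whose intensity is the self-intersection local time of Brownian motion on the torus. The torus of dimension zero gives the Brownian continuum random tree, and no other torus does. Hence the Brownian tree is the limit if and only if the relaxation time is $o(\sqrt n)$. For example, on $(\ZZ/m\ZZ)^{d-1}\times\ZZ/L\ZZ$, $d\ge5$, it gives way to different trees when $L$ reaches the order $m^{(d-1)/3}$.
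\end{abstract}

\section{Introduction}

Peres and Revelle \cite{PR} prove that the distances between random points in the uniform spanning tree of a high-dimensional transitive graph converge to those in the Brownian continuum random tree (CRT) of Aldous \cite{A91}. Archer, Nachmias and Shalev \cite{ANS} strengthen this to convergence in the Gromov--Hausdorff--Prokhorov (GHP) topology. For a graph with $n$ vertices, both works assume the bubble condition \eqref{bubble} below, which says that the graph has local dimension greater than four. They also assume that the mixing time is at most $n^{1/2-a}$ for some $a>0$. They leave open whether a mixing assumption is needed, and what the limit is without one. The present work answers both questions for graphs of degree $o(\sqrt n)$.

\vspace{2mm}

We first describe the graphs. Let $G_n$ be connected vertex-transitive graphs with $n$ vertices, where $n$ tends to infinity along some sequence. We write $p_t$ for the probability that lazy simple random walk on $G_n$ is at its starting point at time $t$, and $t_{\rm rel}$ for the inverse of its spectral gap. The bubble condition is
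\begin{equation}\label{bubble}
\sup_n\sum_{0\le t\le\sqrt n}(t+1)p_t<\infty .
\end{equation}
The uniform spanning tree of $G_n$ is denoted by $\U_n$, its graph distance by $d_n$, and the uniform probability on the vertices by $\mu_n$.

\vspace{2mm}

Next we describe the limits. Let $\TT=\RR^k/\Lambda$ be a flat torus of dimension $0\le k\le3$, which is a point if $k=0$. Let $B$ be stationary Brownian motion on $\TT$, with transition density $h_t(\cdot,\cdot)$ with respect to the Haar probability. Its self-intersection local time is the random measure
\begin{equation}\label{ilt}
\mathsf L(du\,dv)=\lim_{\kappa\to0}h_\kappa(B_u,B_v)\,du\,dv\quad\text{on }\{0\le u<v\}.
\end{equation}
The limit exists in $L^2$ on compact sets away from the diagonal, because $k\le3$ (cf.~\cite{GHR}). Given $B$, let $\Xi$ be a Poisson process with intensity $\mathsf L$. For $\eps>0$, keep only the points $(u,v)$ of $\Xi$ with $v-u>\eps$. Start a particle at $t\ge0$, move it towards $0$, and let it jump to $u$ whenever it reaches the coordinate $v$ of a retained point $(u,v)$. The set $\A^\eps(t)$ swept by the particle is the \emph{ancestral line} of $t$, and we put
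\begin{equation}\label{deps}
d^\eps(t,t')=\mathrm{Leb}\bigl(\A^\eps(t)\,\triangle\,\A^\eps(t')\bigr).
\end{equation}
This is the metric of the tree obtained by cutting the half-line at every $v$ and gluing the piece that starts at $v$ to the point $u$.

We denote by $\mathcal T(\TT)$ the random compact measured real tree, spanned by the support of its measure, with the following property. For every $m$, the distances between $m$ independent samples have the law
\begin{equation}\label{limit}
\lim_{K\to\infty}\ \lim_{\eps\to0}\ \mathrm{Law}\bigl(d^\eps(t_i,t_j)\bigr)_{i,j\le m},\qquad t_1,\dots,t_m\text{ independent and uniform on }[0,K].
\end{equation}
For $k=0$ we have $\mathsf L=du\,dv$, and this is the line-breaking construction of the CRT in \cite{A91}. For $k=1$, cuts occur at a rate equal to the local time of $B$ at its current position. For $k=2,3$ the cuts are dense. Our main result is the following.

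\begin{theorem}\label{thm:main}
Assume that $G_n$ has degree $o(\sqrt n)$ and satisfies \eqref{bubble}. Then every subsequence has a further subsequence along which
\begin{equation}\label{conv}
\Bigl(\U_n,\frac{d_n}{\beta\sqrt n},\mu_n\Bigr)\longrightarrow\mathcal T(\TT)\quad\text{in law for the GHP topology,}
\end{equation}
for some $\beta>0$ and some flat torus $\TT$ of dimension at most three. The torus is a point if and only if $t_{\rm rel}=o(\sqrt n)$ along this subsequence. Conversely, $\mathcal T(\TT)$ exists for every flat torus of dimension at most three, and it is the limit in \eqref{conv} for a sequence of quotients of $\ZZ^5$.
\end{theorem}

The dimension of the torus can be read off from the tree.

\begin{theorem}\label{thm:dim}
Let $D$ be the distance between two independent samples of $\mathcal T(\TT)$, and $k=\dim\TT$. There are $c,c'>0$ such that for all large $q$,
\[
c\,q^{k/2-2}\le1-q^2\,\EE[e^{-qD}]\le c'q^{k/2-2}.
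\]
In particular, trees attached to tori of different dimensions are not equal in law up to a scale factor.
\end{theorem}

\begin{corollary}\label{cor}
Under the assumptions of Theorem~\ref{thm:main}, some deterministic rescaling of $\U_n$ converges to the CRT if and only if $t_{\rm rel}=o(\sqrt n)$.
\end{corollary}

\begin{remark}
The convergence of \cite{PR,ANS} falls in the case $k=0$. The CRT is also the limit for dense graphs \cite{AS}, and, in the sense of sample distances, for the four-dimensional torus \cite{Sch}. The latter violates \eqref{bubble} and is not covered here. We do not know whether $\mathcal T(\TT)$ determines all of $\TT$.
\end{remark}

Let us comment on the proofs. We generate $\U_n$ by the Aldous--Broder algorithm \cite{A90,Br} and follow the walk for a time of order $\sqrt n$. The link between this algorithm and line-breaking appears in \cite{A91,EPW} for the complete graph, and in \cite{ABW} for fast mixing graphs. As in \cite{PR}, we cut time into blocks and use local cut times. In our setting, distant blocks are not independent. We therefore condition on a coarse skeleton of the walk, and show that intersections between blocks are then almost Poisson, with an intensity governed by $\mathsf L$. Sznitman \cite{Sz} and Windisch \cite{W} use such a conditioning on the slow motion to obtain a Poisson picture at a Brownian local time level for the trace of a walk on a cylinder.

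The main difficulty is the removal of the cutoff $\eps$. When $k=3$, the expected number of crossings between a loop shorter than $\eps\sqrt n$ and a longer one does not tend to zero with $\eps$. We enclose these crossings in short windows that no long loop leaves. A separate argument identifies the mass measure, and a height bound from \cite{MNS} gives GHP convergence. The torus is produced from the slow eigenfunctions of $G_n$ by Jordan's theorem, which plays a similar role in \cite{BFT,Ge}. Finally, Theorem~\ref{thm:dim} comes from the determinant formula for loop-erased walk.

\vspace{2mm}

Section~\ref{sec:not} states a general convergence theorem under a local limit hypothesis. Sections~\ref{sec:aux} and \ref{sec:poi} contain the estimates on cut times and on long loops. We treat points sampled along the walk in Section~\ref{sec:times}, and uniform points in Section~\ref{sec:unif}. Section~\ref{sec:torus} derives the local limit hypothesis from \eqref{bubble}, Section~\ref{sec:dim} proves Theorem~\ref{thm:dim}, and Section~\ref{sec:ex} treats discrete tori.

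The letters $c,c'$ stand for positive constants whose values may change. They may depend on $\TT$ and on the bound in \eqref{bubble}; any other dependence is displayed. We omit integer parts where they play no role.

\section{Notation and hypotheses}\label{sec:not}

It is useful to allow weights. Let $P$ be an irreducible, symmetric, positive semidefinite stochastic matrix on a set $V$ of $n$ points, invariant under a transitive group of permutations. Then $\U_n$ denotes the spanning tree with law proportional to the product of $P(x,y)$ over its edges. We write $(X_t)_{t\in\ZZ}$ for the stationary chain, $X[I]$ for its trace on an interval $I$, and $\LE$ for chronological loop erasure. The transition probabilities are $p_t(x,y)$. Note that $p_t=p_t(x,x)=\max_{x,y}p_t(x,y)$ is non-increasing in $t$. Our hypotheses are
\begin{equation}\tag{A1}\label{A1}
\text{the bubble condition \eqref{bubble} holds,}
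\end{equation}
and the existence of a flat torus $\TT$ of dimension at most three and of maps $\pi=\pi_n:V\to\TT$ such that the image of $\mu_n$ converges to the Haar probability and
\begin{equation}\tag{A2}\label{A2}
\lim_n\ \sup_{t\ge a\sqrt n}\ \max_{x,y}\bigl|np_t(x,y)-h_{t/\sqrt n}(\pi x,\pi y)\bigr|=0\quad\text{for every }a>0.
\end{equation}
By monotonicity, \eqref{A1} extends to sums up to any fixed multiple of $\sqrt n$.

\begin{theorem}\label{thm:gen}
Assume \eqref{A1} and \eqref{A2}. The numbers $\alpha_n,\gamma_n$ defined in \eqref{const} are bounded away from $0$ and $\infty$. If $\alpha_n\to\alpha$, then the limits \eqref{limit} exist for the dilated torus $\alpha^{1/4}\TT$, and they are the limit laws of the sample distances of
\[
\Bigl(\U_n,\frac{\sqrt{\alpha_n}}{\gamma_n\sqrt n}\,d_n,\mu_n\Bigr).
\]
If $P$ is the lazy walk on a graph, then $\mathcal T(\alpha^{1/4}\TT)$ exists and the convergence holds in the GHP topology.
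\end{theorem}

We assume \eqref{A1}, \eqref{A2} until the end of Section~\ref{sec:unif}. Choose negative powers of two $\delta=\delta_n\to0$, so slowly that $\delta\ge1/\log n$ and that \eqref{A2} holds with $a=\delta^2/2$. Set
\begin{equation}\label{scales}
r=\lfloor\delta\sqrt n\rfloor,\qquad T=r/\delta\sim\sqrt n,\qquad w=\delta^{5/4}T,\qquad s=\delta^{3/2}T .
\end{equation}
Then $np_t\le c(1+(T/t)^{3/2})$ for $t\ge\delta^2T$. Hence, for $\delta^2\le a\le K$,
\begin{equation}\label{sums}
\sum_{\delta^2T\le t\le aT}tp_t\le c(K)\sqrt a,\qquad\sum_{aT\le t\le KT}p_t\le\frac{c(K)}{T\sqrt a}.
\end{equation}

A \emph{loop} is a pair $u<v$ with $X_u=X_v$. We identify it with the interval $[u,v]$, and say that it \emph{covers} the times $u\le t<v$. It is \emph{short} if $v-u\le s$. A \emph{local cut time} is a time covered by no short loop. The \emph{shape} of a piece of trajectory is its orbit under the group. By transitivity, consecutive pieces have independent shapes.

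Let $E$ be an event determined by $X$ on an interval $J$. Suppose that $g\le v-u$, and that $J\subset(-\infty,v-g]$ or $J\subset[u+g,\infty)$. The Markov property, applied forwards or backwards, gives
\begin{equation}\label{gap}
\PP[E,\ X_u=X_v]\le\PP[E]\,p_g .
\end{equation}

We realize $\U_n$ as the tree of first-entrance edges of $(X_t)_{t\ge0}$, rooted at $X_0$ \cite{A90,Br}. Let $\sigma(t)=\min\{u\ge0:X_u=X_t\}$. The \emph{ancestral line} $\A(t)$ consists of the non-negative iterates of $t$ under the map $t\mapsto\sigma(t)-1$, including $t$ itself. The walk at these times traces the path from $X_t$ to the root, which is the loop erasure of $(X_t,X_{t-1},\dots,X_0)$. Once two lines share a vertex, they share all subsequent times. Therefore
\begin{equation}\label{symdiff}
\bigl|d_n(X_t,X_{t'})-|\A(t)\triangle\A(t')|\bigr|\le2 .
\end{equation}

\section{Auxiliary results on hitting and cut times}\label{sec:aux}

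This section collects the local estimates and defines $\alpha_n$ and $\gamma_n$. The first lemma and the bound \eqref{cut} are variants of estimates in \cite{PR,MNS}. For $S\subset V$ put $\mathcal E_t(S)=\sum_{x,y\in S}\sum_{|u|<t}p_{|u|}(x,y)$.

\begin{lemma}\label{lem:hit}
For non-empty $S\subset V$ and an interval $I$ of times,
\begin{equation}\label{hit1}
\PP\bigl[X[0,t)\cap S\ne\emptyset\bigr]\ge\frac{t|S|^2}{n\,\mathcal E_t(S)},\qquad
\EE\bigl[\mathcal E_t(X[I])\bigr]\le|I|\Bigl(1+4\sum_{j=1}^{t+|I|}jp_j\Bigr).
\end{equation}
If $|I|\le2T$ and $\lambda\ge1$, then with probability at least $1-c/\lambda$,
\begin{equation}\label{hit2}
\begin{array}{l}
\text{every $S\subset X[I]$ is hit within $2T$ steps by an independent walk,}\\
\text{from any starting point, with probability at least $c'|S|^2/(\lambda T|I|)$.}
\end{array}
\end{equation}
\end{lemma}

\begin{proof}
The number of visits to $S$ before time $t$ has mean $t|S|/n$ and second moment at most $t\mathcal E_t(S)/n$. This gives the first bound. The second follows from $\EE[p_u(X_a,X_b)]=p_{u+|a-b|}$. By Markov's inequality, $\mathcal E_T(X[I])\le\lambda|I|$ with probability at least $1-c/\lambda$. Since $p_T(x,y)\ge c/n$ by \eqref{A2}, we obtain \eqref{hit2}.
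\end{proof}

\begin{lemma}\label{lem:cut}
There is $c_0>0$ such that for large $n$,
\begin{equation}\label{cut}
\PP\bigl[X[-r,0]\cap X[1,r]=\emptyset\bigr]\ge c_0 .
\end{equation}
Fix $0<\rho\le1\le A$ and put $\ell=c_0\rho T/2$. With probability at least $1-c(A)\sqrt\rho-o(1)$, at least $\ell$ times $t\in[0,\rho T)$ satisfy $X[0,t]\cap X(t,AT]=\emptyset$.
\end{lemma}

\begin{proof}
Let $Y,Y'$ be independent walks from the same point, with independent lifetimes $\zeta,\zeta'$ such that $\PP[\zeta\ge t]=\PP[\zeta'\ge t]=z^t$, where $z=1-1/T$. Among the pairs $i\le\zeta$, $j\le\zeta'$ with $Y_i=Y'_j$, one has maximal $j$. The Markov property and transitivity give
\[
1\le\sum_{i,j\ge0}z^{i+j}p_{i+j}\ \PP\bigl[Y[0,\zeta]\cap Y'[1,\zeta']=\emptyset\bigr].
\]
The sum is bounded, by \eqref{A1} and $p_T\le c/n$. As $\zeta,\zeta'\ge r$ with probability tending to one, \eqref{cut} follows.

Whether $t$ is a local cut time depends on the shape of the walk on $[t-s,t+s]$. By Chebyshev's inequality, $[0,\rho T)$ contains at least $3c_0\rho T/4$ local cut times with probability $1-o(1)$. The expected number of times in $[0,\rho T)$ covered by a loop in $[0,AT]$ that is not short is at most
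\[
\rho T\sum_{s<t\le AT}(t\wedge\rho T)\,p_t\le c(A)\rho^{3/2}T,
\]
by \eqref{sums}. Markov's inequality completes the proof.
\end{proof}

The \emph{germ} of $X$ is the path formed by the first $\ell$ vertices of $\LE(X[0,\rho T])$, or by all of them if there are fewer. On the event of Lemma~\ref{lem:cut},
\begin{equation}\label{germ}
\text{the germ has $\ell$ vertices and begins $\LE(X[0,t])$ for every $t\in[\rho T,AT]$.}
\end{equation}

We divide time into \emph{blocks} $I_j=[jr,(j+1)r)$. The first $w$ and the last $w$ times of a block are its \emph{margins}, and the rest is its \emph{core} $I_j^\circ$. Consider the ancestral line of the last time of $I_j$, computed with first visits within $I_j$ only. Let $\Gamma_j$ be its intersection with $I_j^\circ$. The walk occupies distinct vertices at the times in $\Gamma_j$, and the sizes $|\Gamma_j|$ are independent and identically distributed. With $X'$ an independent copy of $X$, define
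\begin{equation}\label{const}
\gamma_n=\EE|\Gamma_0|/r,\qquad\alpha_n=\delta^{-2}\,\PP\bigl[X'[I_0^\circ]\cap X[\Gamma_0]\ne\emptyset\bigr].
\end{equation}

\begin{lemma}\label{lem:const}
We have $c\le\alpha_n,\gamma_n\le1+o(1)$. If $\sum_{t\le2r}tp_t\to0$, then $\alpha_n,\gamma_n\to1$.
\end{lemma}

\begin{proof}
The upper bounds are immediate from $|\Gamma_0|\le r$ and a union bound. A time of the core that is covered by no loop inside $I_0$ belongs to $\Gamma_0$. This has probability at least $c_0$, and at least $1-\sum_{t\le r}tp_t$. Finally, \eqref{hit1} and Jensen's inequality for the convex function $(a,b)\mapsto a^2/b$ give $\alpha_n\ge(1-o(1))\gamma_n^2/(1+4\sum_{t\le2r}tp_t)$.
\end{proof}

\section{Long loops are almost Poisson}\label{sec:poi}

We now identify the law of the intersections between distant blocks. Fix an integer $K$ and $\eps\in(0,1)$, and assume $\alpha_n\to\alpha$. A loop is \emph{medium} if $s<v-u\le\eps T$. It is \emph{long} if it lies in $[0,KT)$ and $v-u>\eps T$. Let $\mathcal P$ be the set of pairs $0\le i<j<K/\delta$ with $(j-i-1)\delta\ge\eps$, and put
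\[
\xi_{ij}=\mathbf 1\{X[I_i^\circ]\cap X[\Gamma_j]\ne\emptyset\},\qquad\Xi_n=\sum_{(i,j)\in\mathcal P}\xi_{ij}\,\delta_{(i\delta,j\delta)} .
\]
Write $\Delta=\{0\le u<v\le K:\ v-u>\eps\}$. For $0<\eta<\eps$, let $\Delta_a$ be the set of points of $\Delta$ with a coordinate in $[a\eta,(a+1)\eta)$.

\begin{lemma}\label{lem:two}
Consider the pairs of long loops $[u,v]$, $[u',v']$ such that $|u-u'|\vee|v-v'|\ge w$ and some end of one is within $\eta T$ of some end of the other. For large $n$, their expected number is at most $c(K,\eps)\sqrt\eta$. Moreover $\sum_a\EE[\mathsf L(\Delta_a)^2]\le c(K,\eps)\sqrt\eta$.
\end{lemma}

\begin{proof}
Put $g=|u-u'|\vee|v-v'|$. By \eqref{gap}, both loops occur with probability at most $p_{\eps T}\,p_{g\wedge\eps T}$. Summing $p_{\eps T}$ over $u,v$ gives at most $c(K,\eps)$. For fixed $u,v$, the pairs $u',v'$ with $g\le\eta T$ contribute at most $c\sum_{w\le g\le\eta T}gp_g\le c\sqrt\eta$. For the other pairs, one end has at most $c\eta T$ possible values, and the sum over the second end is at most $c(K,\eps)/(T\sqrt\eta)$ by \eqref{sums}. The same computation with integrals applies to the approximations in \eqref{ilt}, and proves the last claim.
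\end{proof}

In particular, $\mathsf L$ charges no horizontal or vertical line.

\begin{proposition}\label{pr:poi}
$\Xi_n$ converges in law to a point process that is Poisson with intensity $\alpha\mathsf L|_\Delta$, conditionally on $B$.
\end{proposition}

\begin{proof}
Let $\eta<\eps$ be a negative power of two. Condition on the skeleton $(X_{a\eta T})_{0\le a\le K/\eta}$. The pieces between skeleton times become independent bridges, and for large $n$ each block lies in one piece. Let $\lambda_{ij}$ be the conditional mean of $\xi_{ij}$, and $M_n^\eta=\sum_{\mathcal P}\lambda_{ij}\delta_{(i\delta,j\delta)}$. Let $M^\eta$ be the conditional mean of $\mathsf L|_\Delta$ given $(B_{a\eta})_{a\le K/\eta}$. It has density $\int f_u(z)f_v(z)\,dz$, where $f_u$ is the conditional density of $B_u$. We claim that
\begin{equation}\label{intens}
M_n^\eta\longrightarrow\alpha M^\eta\quad\text{in law.}
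\end{equation}

The blocks within $\kappa T$ of a skeleton time contribute at most $c(K,\eps)\kappa/\eta+o(1)$ to the mean of $M_n^\eta$, and the analogous bound holds for $M^\eta$. So we may restrict attention to the other blocks, for fixed $\kappa>0$. The conditional law of two of them has a density with respect to the law of two independent stationary blocks. This density is a product of two factors of the form
\begin{equation}\label{dens}
\frac{np_{t}(X_{a\eta T},x)\ np_{t'}(y,X_{(a+1)\eta T})}{np_{\eta T}(X_{a\eta T},X_{(a+1)\eta T})},\qquad t,t'\ge\kappa T,
\end{equation}
where $x,y$ are the endpoints of the block.

For two independent stationary blocks, the intersection defining $\xi_{ij}$ has probability $\alpha_n\delta^2$. Given this intersection, each of the four endpoints is uniform, by transitivity. Their images under $\pi$ are also within $o(1)$ of each other, in probability. Indeed, a union bound over the meeting times bounds the probability of an intersection at $\pi$-distance more than $\tau$ from one of the endpoints by
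\[
\frac{4r^2}n\,\max_{t\le r}\PP[\mathrm{dist}(\pi X_0,\pi X_t)>\tau]=o(\delta^2).
\]
The last equality holds because, by \eqref{A2}, both $\pi X_0$ and $\pi X_t$ are likely to be close to $\pi X_{\kappa'T}$ when $\kappa'$ is small. Inserting \eqref{A2} into \eqref{dens}, we find uniformly that
\[
\lambda_{ij}=\alpha_n\delta^2\Bigl(\int f_{i\delta}(z)f_{j\delta}(z)\,dz+o(1)\Bigr),
\]
where the functions $f$ are computed from $(\pi X_{a\eta T})_a$. This vector converges in law to $(B_{a\eta})_a$, so \eqref{intens} follows.

Call two pairs in $\mathcal P$ neighbours if they use a common piece. Given the skeleton, $\xi_{ij}$ is independent of the family indexed by its non-neighbours. By \cite[Theorem~2]{AGG}, the conditional law of $\Xi_n$ is within total variation distance $c(b_1+b_2)$ of the Poisson law with intensity $M_n^\eta$. Here $b_1$ is the sum of $\lambda_{ij}\lambda_{i'j'}$ over neighbours, and $b_2$ is the sum of the conditional means of $\xi_{ij}\xi_{i'j'}$ over distinct neighbours.

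Lemma~\ref{lem:two} gives $\EE b_2\le c(K,\eps)\sqrt\eta$. Also $b_1\le\sum_aM_n^\eta(\Delta_a)^2$. This sum converges in law to $\alpha^2\sum_aM^\eta(\Delta_a)^2$, whose mean is at most $c(K,\eps)\sqrt\eta$ by Jensen's inequality and Lemma~\ref{lem:two}. Finally, $M^\eta\to\mathsf L|_\Delta$ as $\eta\to0$, by martingale convergence. We conclude by letting $n\to\infty$ and then $\eta\to0$.
\end{proof}

\section{Proof of the result for points on the walk}\label{sec:times}

Our next aim is to show that the process $\Xi_n$ determines the distances between typical points of $X[0,KT)$. Let $t_1,\dots,t_m$ be independent and uniform on $[0,K]$. Let $\mathsf D_{n,K}$ be the law of the matrix of the numbers $d_n(X_{t_iT},X_{t_jT})/(\gamma_nT)$. Let $\mathsf D_K^\eps$ be the law of the matrix $(d^\eps(t_i,t_j))$, built from a Poisson process of intensity $\alpha\mathsf L$.

\begin{proposition}\label{pr:times}
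The Prokhorov distance between $\mathsf D_{n,K}$ and $\mathsf D_K^\eps$ tends to $0$ as $n\to\infty$ and then $\eps\to0$.
\end{proposition}

The proof uses the following lemma, which we prove afterwards. Only blocks in $[0,KT)$ are considered.

\begin{lemma}\label{lem:bad}
For small $\eps$ there is a random set $\mathcal B$ of \emph{bad} blocks with $\EE[\delta|\mathcal B|]\le c(K)\sqrt\eps+o(1)$, such that the following statements hold with probability at least $1-c(K)\eps^{1/8}-o(1)$.
\begin{itemize}
\item[(a)] Each margin contains a local cut time at distance more than $2s$ from the ends of its block.
\item[(b)] Each long loop joins the cores of a pair of blocks in $\mathcal P$. No block belongs to two different pairs joined by long loops.
\item[(c)] Each block that meets a medium loop is bad. For each long loop, either both end blocks are good, or all blocks that it meets are bad.
\end{itemize}
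\end{lemma}

\begin{proof}[Proof of Proposition~\ref{pr:times}]
Call a block \emph{special} if it contains an end of a long loop. The expected number of special blocks is at most $c(K,\eps)$. We may therefore assume that (a)--(c) hold, and that the sampled times lie in good blocks that are not special. Let $t$ be one of them. Define the \emph{block line} $\hat\A(t)$ as follows: start from the block of $t$, and move from $j$ to $i$ if $(i,j)\in\mathcal P$ and $\xi_{ij}=1$, and to $j-1$ otherwise. By (b) this is well defined. We claim that for every good block $j$ that is not special and does not contain $t$,
\begin{equation}\label{track}
\A(t)\cap I_j^\circ=\Gamma_j\ \text{ if }j\in\hat\A(t),\qquad\A(t)\cap I_j=\emptyset\ \text{ otherwise.}
\end{equation}

Each step of $\A(t)$ is a unit step, preceded possibly by a jump along a loop. By (c), the only jumps that can pass over a good block are those along long loops with good end blocks. The same holds for $\hat\A(t)$. In the absence of such a jump, both lines thus pass from one good block to the next lower good block.

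Suppose that $\A(t)$ enters a good block $j$ in this way. No medium loop meets $I_j$, so the line enters within $s+1$ of the top. Let $\tau'<\tau$ be the local cut times given by (a) in the two margins. No long loop ends in a margin, so $\A(t)$ passes through $\tau$. So does the line defining $\Gamma_j$. If $v\in(\tau',\tau]$ is not the upper end of a long loop, then $\sigma(v)>\tau'$, and the two lines make the same step from $v$. They therefore agree until they reach $\tau'$ or the upper end of a long loop.

By (b), the second possibility occurs exactly when $\xi_{ij}=1$ for some $(i,j)\in\mathcal P$. In that case $\A(t)$ jumps into the good block $i$, as does $\hat\A(t)$. Block $i$ contains no upper end of a long loop, again by (b), so both lines continue to the next lower good block. The same is true in the starting block. By induction, the two lines visit the same good blocks, and \eqref{track} holds.

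By Kolmogorov's maximal inequality, $T^{-1}\sum_{j\in J}(|\Gamma_j|-\gamma_nr)$ tends to $0$ in probability, uniformly over intervals $J$ of blocks. For fixed $\eps$, each block line is the union of a tight number of intervals. Hence \eqref{symdiff} and \eqref{track} give, for two sampled times $t,t'$,
\[
\Bigl|\frac{d_n(X_t,X_{t'})}{\gamma_nT}-\delta\,|\hat\A(t)\triangle\hat\A(t')|\Bigr|\le c\,\delta|\mathcal B|+o(1),
\]
where the last term tends to $0$ in probability. Up to such a term, $\delta|\hat\A(t)\triangle\hat\A(t')|$ is the distance \eqref{deps} built from $\Xi_n$. That distance is continuous in the point configuration whenever all coordinates and sampled times are distinct. This holds almost surely in the limit, so Proposition~\ref{pr:poi} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bad}]
By \eqref{cut} and independence of shapes, (a) fails with probability at most $cK\delta^{-1}e^{-c'w/s}=o(1)$. The expected number of long loops with an end in a margin, or with length at most $\eps T+2r$, is at most $c(K,\eps)(w/r+\delta)=o(1)$. Together with Lemma~\ref{lem:two}, applied with $\eta$ arbitrarily small, this gives (b).

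Call a long loop of length $l>\eps T+2r$ \emph{touched} if one of its end blocks meets a medium loop. A medium loop of length $e$ can do so in at most $c(e+r)$ positions, and \eqref{gap} applies with $g=(l-e)/2$. So the expected number of touched loops with length in a set $\mathcal L$ is at most
\begin{equation}\label{touched}
cKT\sum_{s<e\le\eps T}(e+r)p_e\sum_{l\in\mathcal L}p_{(l-e)/2}.
\end{equation}
By \eqref{sums}, $\sum_e(e+r)p_e\le c\sqrt\eps+o(1)$, and the inner sum is at most $c(K)(T(\eps T+2r-e))^{-1/2}$. For $e>\eps T/2$ we also have $(e+r)p_e\le c/(T\sqrt\eps)$. Splitting the outer sum at $\eps T/2$ shows that \eqref{touched} is at most $c(K)+o(1)$.

Let $b$ be the multiple of $r$ closest to $\eps^{3/4}T$. If $\mathcal L$ contains only lengths above $b$, the inner sum is at most $c(K)\eps^{-3/8}/T$, so \eqref{touched} is at most $c(K)\eps^{1/8}+o(1)$. We may thus assume that all touched loops have length at most $b$.

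Let $E_a$ be the event that a touched loop of length at most $b$ has its upper end in $[ab,(a+1)b)$. It is determined by the walk on $[(a-2)b,(a+2)b]$, and $\sum_a\PP[E_a]\le c(K)+o(1)$. When $E_a$ occurs, we call $[(a-3)b,(a+3)b)$ a \emph{window}. Consider a long loop with one end in this interval and the other outside, at distance $t$ from it. Then \eqref{gap} applies with $E=E_a$ and $g=t\vee\eps T$. So the expected number of long loops with exactly one end in some window is at most
\[
c\,b\sum_a\PP[E_a]\sum_{t\le KT}p_{t\vee\eps T}\le c(K)\eps^{1/4}+o(1).
\]

Declare a block bad if it meets a medium loop or lies in a window. The bound on $\EE[\delta|\mathcal B|]$ follows from the estimates above. Outside the events we have excluded, a long loop either lies in a window, or is untouched and has no end in any window. This is (c).
\end{proof}

\section{Proof of the result for uniform points}\label{sec:unif}

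To deduce Theorem~\ref{thm:gen}, we compare $\mu_n$ with the empirical measure of the walk. The comparison rests on the fact that a path in $\U_n$ from a uniform point begins like a short loop-erased walk. We obtain this by killing, as in \cite{PR}.

\begin{lemma}\label{lem:start}
Let $\kappa>0$, let $\rho$ be small enough depending on $\kappa$, and let $n$ be large. Let $x\in V$, and let $U_1,U_2$ be uniform points, independent of each other and of $\U_n$. There is a coupling with two independent germs such that, with probability at least $1-\kappa$, the germs have $\ell$ vertices and begin the paths in $\U_n$ from $U_1$ and $U_2$ to $x$.
\end{lemma}

\begin{proof}
We first show that for every $\tau>0$,
\begin{equation}\label{sublin}
\EE|\LE(X[0,t])|\le3\tau t+c(\tau)T\quad\text{for all }t\text{ and large }n.
\end{equation}
Divide time into intervals of length $T$. Consider the vertices that are added to the evolving loop erasure during one interval and are still present at its end. If there are more than $\tau T$ of them, let $S$ consist of the first $\tau T$. After any later visit to $S$, all the others have been erased. By \eqref{hit2}, such a visit occurs within $c(\tau)T$ steps, except with probability $\tau$. Summing over the intervals gives \eqref{sublin}.

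Now kill the walk with probability $q/T$ at each step. Let $Y$ start at $x$, with lifetime $\zeta$, and put $W=\LE(Y[0,\zeta])$. We claim that
\begin{equation}\label{sun}
\begin{array}{l}
\text{an independent killed walk hits $W$ with probability tending to $1$}\\
\text{as $n\to\infty$ and then $q\to0$.}
\end{array}
\end{equation}
We may assume $\zeta\ge T$. Put $\rho'=q/\sqrt\tau$ and $I=[\zeta-\rho'T,\zeta]$. By \eqref{A2} and \eqref{sublin}, the probability that $Y[I]$ meets $\LE(Y[0,\zeta-T])$ is at most $c\sqrt\tau+c(\tau)q$. By Lemma~\ref{lem:cut} for the reversed walk, at least $c\rho'T$ times $t\in I$ satisfy $Y[\zeta-T,t]\cap Y(t,\zeta]=\emptyset$, except with probability $c\sqrt{\rho'}+o(1)$. Outside these two events, the corresponding vertices $Y_t$ are distinct and belong to $W$.

By \eqref{hit2}, except with probability $c/\lambda$, the expected hitting time of $W$ is then at most $c\lambda T/\rho'$. The second walk is therefore killed first with probability at most $c\lambda\sqrt\tau$. Taking $\lambda=\tau^{-1/4}$ and $\tau$ small proves \eqref{sun}.

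Wilson's algorithm with killed walks generates a forest $F$. It is the restriction to the original edges of the spanning tree of a network with one extra vertex. By negative association, $F$ can be coupled with $\U_n$ so that $F\subset\U_n$ (see \cite[Chapters 4 and 10]{LP}). Run the algorithm from $x$, $U_1$, $U_2$ in this order. Choose $q$ small, then $A$ large, then $\rho$ small. By \eqref{sun}, with probability close to one, each of the last two walks is stopped on the earlier branches, before being killed and before time $AT$. It is stopped before time $\rho T$ with probability at most $c\rho/q$, by a union bound. The lemma now follows from \eqref{germ}.
\end{proof}

For probabilities $\nu,\nu'$ on $V$, let $\mathsf W(\nu,\nu')$ be the minimum of $\EE[1\wedge d_n(y,y')/T]$ over couplings of $y\sim\nu$ and $y'\sim\nu'$. Let $\mu_{n,K}$ be the empirical measure of $(X_t)_{0\le t<KT}$.

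\begin{proposition}\label{pr:mass}
We have $\lim_{K\to\infty}\limsup_n\EE[\mathsf W(\mu_{n,K},\mu_n)]=0$. Moreover, for every $\tau>0$ there is $K_0$ such that for large $n$,
\begin{equation}\label{cover}
\EE\bigl[\mu_n\{y:d_n(y,X[0,K_0T])>\tau T\}\bigr]\le\tau .
\end{equation}
\end{proposition}

\begin{proof}
Let $R_t=X[0,t]$, a subtree of $\U_n$, and let $\mathcal F_t=\sigma(X_0,\dots,X_t)$. Let $\Pi_ty$ be the point of $R_t$ closest to $y$ in $\U_n$. The first-entrance tree $\U^t$ of $(X_{t+u})_{u\ge0}$ has the law of $\U_n$, conditionally on $\mathcal F_t$. Vertices outside $R_t$ have the same parent in both trees. Hence the path in $\U^t$ from $y$ to $X_t$ follows $\U_n$ until it first meets $R_t$, which it does at $\Pi_ty$.

Let $\nu$ be either $\mu_n$ or the empirical measure $m_t$ of $(X_{t+u})_{0\le u<AT}$. Let $y_1,y_2$ be independent samples of $\nu$, given the whole walk. We claim that for $A$ large and then $\rho$ small, the paths in $\U^t$ from $y_1,y_2$ begin, with probability close to one, with two germs that are independent of each other and of $\mathcal F_t$.

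For $\nu=\mu_n$ this is Lemma~\ref{lem:start}. For $\nu=m_t$, write $y_i=X_{t+u_i}$. The path from $y_i$ is the loop erasure of the walk run backwards from $t+u_i$ to $t$. By \eqref{germ}, it is likely to begin with the germ of this reversed walk, which depends only on the times in $[t+u_i-\rho T,t+u_i]$. The times $0,u_1,u_2$ are $\sqrt AT$-separated except with probability $c/\sqrt A$. By \eqref{A2}, the two pieces and $\mathcal F_t$ are then close to independent in total variation. This proves the claim.

By \eqref{hit2}, an independent germ meets $R_t$ with probability close to one if $t/T$ is large enough, depending on $\rho$. Let $\nu_t$ be the conditional law, given $\mathcal F_t$, of its first point in $R_t$ (taken to be $X_0$ if there is none). We have shown the following. Given $\kappa,\tau>0$, there are $A$, $\rho$ and $K_1$ such that for large $n$, for all $t\ge K_1T$, for both choices of $\nu$, and for every $\mathcal F_t$-measurable $C\subset R_t$,
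\begin{equation}\label{twosample}
\EE\bigl[\nu\{y:d_n(y,\Pi_ty)>\tau T\}\bigr]\le\kappa,\qquad\EE\bigl[(\nu(\Pi_t^{-1}C)-\nu_t(C))^2\bigr]\le\kappa .
\end{equation}
For the second bound, write the left side as $\EE\prod_{i=1,2}(\mathbf 1\{\Pi_ty_i\in C\}-\nu_t(C))$.

Taking $\kappa=\tau$ gives \eqref{cover}. The tree $R_{K_0T}$ has at most $K_0T$ edges. Cutting its contour shows that it is covered by $J\le2K_0/\tau+1$ sets of diameter at most $\tau T$. For $t\ge K_0T$, the points of $R_t$ within $\tau T$ of $R_{K_0T}$ thus split into $J$ sets of diameter at most $3\tau T$, all $\mathcal F_t$-measurable. Apply \eqref{twosample} to these sets, with $\kappa=(\tau/J)^2$. Together with \eqref{cover}, this gives $\EE[\mathsf W(m_t,\mu_n)]\le c\tau$ for all $t$ beyond a fixed multiple of $T$. Since $\mathsf W$ is convex, averaging over consecutive intervals of length $AT$ proves the first claim.
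\end{proof}

We use the following result of Michaeli, Nachmias and Shalev \cite[Section 3.3]{MNS}, which adapts a bound of Hutchcroft \cite{H}. Consider lazy walk on a finite connected regular graph. For a non-empty set $W$, let $p_t^W$ be the transition probabilities of the walk killed on $W$, and put $\mathsf B_W=\sum_t(t+1)\max_xp_t^W(x,x)$. Let $y\notin W$, and sample the uniform spanning tree of the graph with $W\cup\{y\}$ contracted. If $\mathsf B_W\le\mathsf B$, then
\begin{equation}\label{height}
\PP[\text{the subtree hanging from $y$ has height at least }l]\le c(\mathsf B)/l,\qquad l\ge1.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
The bounds on $\alpha_n,\gamma_n$ are in Lemma~\ref{lem:const}. By Proposition~\ref{pr:times}, $\mathsf D_K^\eps$ is Cauchy as $\eps\to0$, and its limit $\mathsf D_K$ is also the limit of $\mathsf D_{n,K}$. In the same way, Proposition~\ref{pr:mass} shows that $\mathsf D_K$ converges as $K\to\infty$, to the limit law of the sample distances of $(\U_n,d_n/(\gamma_nT),\mu_n)$. Multiplying time by $\sqrt\alpha$ and space by $\alpha^{1/4}$ turns $\alpha\mathsf L$ into the self-intersection local time on $\alpha^{1/4}\TT$. This proves the first assertion.

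Now let $P$ be the lazy walk on a graph. Let $U,U_0,U_1,\dots$ be independent uniform points, and let $W_m$ be the subtree spanned by $U_0,\dots,U_m$. Fix $\kappa,\tau>0$. By Lemma~\ref{lem:start} and \eqref{hit2}, except with probability $\kappa$, the path $W_1$ is hit within $2T$ steps from any point with probability at least $c(\kappa)$. For $t>T$ we then have
\[
p_t^{W_1}(x,x)\le p_T\,(1-c(\kappa))^{\lfloor(t-T)/2T\rfloor}.
\]
With \eqref{A1}, this gives $\mathsf B_{W_1}\le c'(\kappa)$. The same bound holds for every set containing $W_1$.

Put $l=\tau T$. If some vertex is at distance at least $3l$ from $W_m$, then at least $l$ vertices $y$ satisfy $d_n(y,W_m)\ge l$ and carry a subtree of height at least $l$ pointing away from $W_m$. Given $W_m$ and the path from $y$ to $W_m$, the rest of $\U_n$ is the uniform spanning tree of the graph with these contracted. So \eqref{height} and Markov's inequality give
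\[
\PP\bigl[\max_yd_n(y,W_m)\ge3\tau T\bigr]\le\kappa+c(\kappa)\,\frac n{l^2}\,\PP[d_n(U,W_m)\ge\tau T].
\]
The last probability tends to $0$ as $n\to\infty$ and then $m\to\infty$. Indeed, by \eqref{cover}, most of the mass lies in a bounded number of sets of arbitrarily small rescaled diameter.

Thus $\U_n$ is close in Hausdorff distance to $W_m$, a union of $m$ paths with tight rescaled lengths. The sequence is therefore GHP-tight, and every limit is a compact real tree spanned by the support of its measure. The law of such a tree is determined by the laws of its sample distances (cf.~\cite{GPW}). This completes the proof.
\end{proof}

\section{The slow motion lives on a flat torus}\label{sec:torus}

In this section we show that \eqref{A2} is automatic along subsequences. This is the only place where the bound on the degree is used.

\begin{proposition}\label{pr:torus}
Under the assumptions of Theorem~\ref{thm:main}, every subsequence has a further subsequence along which \eqref{A2} holds. The torus is a point if and only if $t_{\rm rel}=o(\sqrt n)$ along it.
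\end{proposition}

\begin{proof}
Write the eigenvalues of $P$ as $e^{-\lambda_i/\sqrt n}$, with $0=\lambda_0<\lambda_1\le\dots\le\infty$. Let $\phi_i$ be real eigenfunctions, orthonormal in $L^2(\mu_n)$, with $\phi_0=1$. By \eqref{bubble} and monotonicity, $\sum_ie^{-\lambda_it/\sqrt n}=np_t\le cn/t^2$ for $1\le t\le\sqrt n$. Hence
\begin{equation}\label{weyl}
|\{i:\lambda_i\le a\}|\le c(1+a^2)\quad\text{for all }a\ge0 .
\end{equation}
Pass to a subsequence along which each $\lambda_i$ converges to some $\lambda_i^*\in[0,\infty]$. Group the indices with finite $\lambda_i^*$ according to this value.

For a fixed group $\mathcal I$ and large $n$, the span of $(\phi_i)_{i\in\mathcal I}$ is invariant under automorphisms. So $F_{\mathcal I}=(\phi_i)_{i\in\mathcal I}$ maps $V$ into the sphere of radius $|\mathcal I|^{1/2}$, equivariantly for an orthogonal representation of $\mathrm{Aut}(G_n)$. By transitivity, for every $x$,
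\begin{equation}\label{jumps}
\sum_yP(x,y)|F_{\mathcal I}(x)-F_{\mathcal I}(y)|^2=2\sum_{i\in\mathcal I}(1-e^{-\lambda_i/\sqrt n})\le c(\mathcal I)/\sqrt n .
\end{equation}
As the degree is $o(\sqrt n)$, the images of neighbours are at distance $o(1)$.

Let $F_n$ be the combined map into the product of the spheres. Along a further subsequence, $F_n(V)$ converges in the Hausdorff sense to a compact set $M$, and the images of $\mathrm{Aut}(G_n)$ in the product of the orthogonal groups converge to a compact group $\mathcal K$. This group acts transitively on $M$, and $M$ is connected by \eqref{jumps}. So the identity component $\mathcal K_0$ also acts transitively.

By Jordan's theorem, a finite subgroup of $O(m)$ has an abelian subgroup of index bounded in terms of $m$. This property passes to Hausdorff limits. So every projection of $\mathcal K_0$ to finitely many factors is abelian, and $\mathcal K_0$ is abelian. We can thus regard $M$ as a compact connected abelian group. Any limit of the images of $\mu_n$ is invariant, and is therefore the Haar probability of $M$.

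The coordinate functions $z_i$ are orthonormal on $M$. Define
\[
h_t(z,z')=\sum_{i:\lambda_i^*<\infty}e^{-\lambda_i^*t}z_iz_i',
\]
and let $\pi_nx$ be a point of $M$ nearest to $F_n(x)$. By \eqref{weyl} and transitivity, the tails of the spectral expansions are uniformly small. Hence the convergence in \eqref{A2} holds for $t/\sqrt n$ in compact subsets of $(0,\infty)$. It follows that $h_t$ is a symmetric, translation invariant Markov semigroup. Each character $\chi\in\hat M$ is an eigenfunction, with eigenvalue $e^{-t\psi(\chi)}$ for some $\psi(\chi)\in[0,\infty]$. The characters with $\psi(\chi)<\infty$ have the same linear span as the coordinates, so they separate points.

It remains to identify $\psi$. For fixed $i$ with $\lambda_i^*<\infty$, the process $\phi_i(X_t)$ is a martingale plus a drift of size $O(n^{-1/2})$ per step. By \eqref{jumps}, the martingale has increments $o(1)$ and conditional variances $O(n^{-1/2})$. The Burkholder--Rosenthal inequality gives
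\[
\limsup_n\EE|\phi_i(X_{t\sqrt n})-\phi_i(X_0)|^4\le c(i)\,t^2\quad\text{for }t\le1 .
\]
Let $Z_t$ be an increment of the semigroup over time $t$. If $\psi(\chi),\psi(\chi')<\infty$, the Cauchy--Schwarz inequality shows that
\[
\EE\bigl[|\chi(Z_t)-1|^2|\chi'(Z_t)-1|^2\bigr]=4-4e^{-t\psi(\chi)}-4e^{-t\psi(\chi')}+2e^{-t\psi(\chi+\chi')}+2e^{-t\psi(\chi-\chi')}
\]
is $O(t^2)$ as $t\to0$. Therefore
\[
\psi(\chi+\chi')+\psi(\chi-\chi')=2\psi(\chi)+2\psi(\chi').
\]
So $\{\psi<\infty\}$ is a subgroup that separates points, hence equals $\hat M$, and $\psi$ is a quadratic form on it.

The group $\hat M$ is torsion-free, since $M$ is connected. If it contains $k$ independent elements, then $h_t(z,z)\ge c\,t^{-k/2}$. But \eqref{bubble} and Fatou's lemma give $\int_0^1t\,h_t(z,z)\,dt<\infty$. So $\hat M$ has rank $k\le3$. By \eqref{weyl}, $\psi$ has finite sublevel sets. Thus $\psi$ is positive definite on $\hat M\otimes\RR$, and $\hat M$ is a lattice in this space.

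Consequently $M$ is a flat torus with heat kernel $h_t$. In particular $\lambda_1^*>0$, which extends the convergence in \eqref{A2} to all $t\ge a\sqrt n$. Finally $t_{\rm rel}/\sqrt n\to1/\lambda_1^*$, and $\lambda_1^*=\infty$ exactly when $M$ is a point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{pr:torus}, and pass to a subsequence along which $\alpha_n\to\alpha$ and $\gamma_n\to\gamma$. Theorem~\ref{thm:gen} gives \eqref{conv} with $\beta=\gamma/\sqrt\alpha$. The converse statement is contained in Theorem~\ref{thm:ex} below.
\end{proof}

\section{Estimates on the distance between two points}\label{sec:dim}

We prove Theorem~\ref{thm:dim} by computing on a convenient approximation of $\TT$. For $k=0$, $D$ has density $xe^{-x^2/2}$ and the claim is elementary, so let $1\le k\le3$. Write $h_t(z,z)=\sum_\chi e^{-t\psi(\chi)}$, with $\chi$ in the dual lattice $\Lambda^*$ and $\psi(\chi)=2\pi^2|\chi|^2$. For $q\ge2$ put
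\[
\mathsf a(q)=\sum_{\chi\ne0}\frac q{\psi(\psi+q)},\qquad\mathsf b(q)=\sum_\chi\frac1{(\psi+q)^2}\asymp q^{k/2-2}.
\]
For $k=1,2,3$, the order of $\mathsf a(q)$ is $1$, $\log q$, $\sqrt q$ respectively. Hence
\begin{equation}\label{ab}
(\mathsf a(q)/q)^2=o(\mathsf b(q))\quad\text{as }q\to\infty.
\end{equation}

Let $V=(L^{-1}\Lambda)/\Lambda$ and $n=L^k$. In this section we write $T=\sqrt n$. Take $P(x,y)$ proportional to $h_{1/T}(x,y)$. We have $L^2/T\ge\sqrt L$. By Poisson summation, the eigenvalues of $P$ are positive and equal to $e^{-\psi(\chi)/T}+O(e^{-c\sqrt L})$, where $\chi$ runs over shortest representatives of $\Lambda^*/L\Lambda^*$. It follows that $np_t(x,y)=h_{t/T}(x,y)+o(1)$, uniformly in $t\ge1$. So \eqref{A1} and \eqref{A2} hold, and $\sum_{t\le2r}tp_t\le c\sqrt\delta$. By Lemma~\ref{lem:const} and Theorem~\ref{thm:gen}, the distance $D_n$ between two uniform points satisfies $D_n/T\to D$ in law.

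Fix a large $q$ and put $z=e^{-q/T}$. Let $\zeta$ be independent of $X$, with $\PP[\zeta\ge t]=z^t$, and set
\[
\omega=\LE(X[0,\zeta]),\qquad\mathsf x=|\omega|/T,\qquad\mathsf y=(\zeta+1)/T .
\]
Let $J$ be the matrix of ones. The matrices $H_q=\sum_{t\ge1}e^{-qt/T}(P^t-J/n)$, $q\ge0$, are positive semidefinite and decrease with $q$. For a constant $A\ge1$, put $H'=H_0-H_{Aq}$. The diagonal entries of $H_0-H_q$ and $H'$ are $a/T$ and $a'/T$, where $a\to\mathsf a(q)$ and $a'\to\mathsf a(Aq)\le A\mathsf a(q)$. They bound all other entries in absolute value. Define
\[
S=\frac1T\sum_{0\le u,v\le\zeta}H'(X_u,X_v),\qquad S''=\frac1T\sum_{0\le u,v\le\zeta}|H_{Aq}(X_u,X_v)| .
\]

\begin{lemma}\label{lem:mom}
For large $q$ and $i=0,1$,
\begin{align}
&0\le\lim_n\EE[a\mathsf y^2-S]\le\frac2q\sqrt{\mathsf b(q)\mathsf b(Aq)},\label{m1}\\
&\limsup_n\EE\bigl[\mathsf y^i(\mathsf y-\mathsf x+S'')\bigr]\le c\,\mathsf b(q)/q^{1+i},\label{m2}\\
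&\liminf_n\EE[\mathsf y-\mathsf x]\ge c'\,\mathsf b(q)/q.\label{m3}
\end{align}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
Let $\omega$ be a self-avoiding path from $X_0$ with $j$ edges, and let $P(\omega)$ be the product of their weights. The probability that $\LE(X[0,\zeta])=\omega$ is $(1-z)z^jP(\omega)\det(g|_\omega)$, where $g=\sum_{t\ge0}z^tP^t$ (see \cite[Chapter 9]{LL}). Note that $g=I+H_q+\frac z{(1-z)n}J$. From now on all matrices are restricted to $\omega$. With $\mathsf c_q=\langle1,(I+H_q)^{-1}1\rangle\in[0,|\omega|]$, this probability equals
\[
z^jP(\omega)\det(I+H_q)\,\bigl(1-z+z\mathsf c_q/n\bigr).
\]
By Jacobi's identity and the matrix-tree theorem, its limit as $q\to0$ is $\PP[\omega\subset\U_n]/n$. This is the law of the path from $X_0$ to a uniform point. Taking the ratio of the two expressions, we get
\begin{equation}\label{ratio}
\EE[z^{D_n}]=\EE\Bigl[\frac{\mathsf c_0\,e^\Theta}{(1-z)n+z\mathsf c_q}\Bigr],\qquad\Theta=\log\frac{\det(I+H_0)}{\det(I+H_q)} .
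\end{equation}
Up to a factor $1+o(1)$, the denominator lies between $qT$ and $(q+\mathsf y)T$.

Put $C=\mathsf c_0/T$ and $S'=\langle1,H'1\rangle/T\in[0,a'\mathsf x^2]$. The matrix inequalities
\[
I-H_0\le(I+H_0)^{-1}\le(I+H')^{-1}\le I-H'+H'^2
\]
give
\[
\mathsf x-S'-S''\le C\le\mathsf x-S'+a'^2\mathsf x^3 .
\]
Differentiating $\log\det$ along the segment from $I+H_q$ to $I+H_0$ gives $0\le\Theta\le a\mathsf x$, and also
\[
\Theta\ge a\mathsf x-\mathrm{Tr}\bigl(H_0(H_0-H_q)\bigr)\ge a\mathsf x-a(a'\mathsf y^2+S'').
\]
Combining these bounds, we find
\begin{equation}\label{expand}
-S''-2a\mathsf y(a'\mathsf y^2+S'')\ \le\ Ce^\Theta-(\mathsf x+a\mathsf x^2-S')\ \le\ (a^2+a'^2)\mathsf y^3e^{a\mathsf y}.
\end{equation}
The vertices of $\omega$ correspond to a subset of the times in $[0,\zeta]$. Hence
\begin{equation}\label{replace}
\bigl|\mathsf x+a\mathsf x^2-S'-\bigl(\mathsf y-(\mathsf y-\mathsf x)+a\mathsf y^2-S\bigr)\bigr|\le2(a+a')\,\mathsf y(\mathsf y-\mathsf x).
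\end{equation}

Take expectations in \eqref{expand} and \eqref{replace}, multiply by $q$, and let $n\to\infty$. The variable $\mathsf y$ converges to an exponential variable of mean $1/q$, and $\mathsf a(q)\le q/2$ for large $q$. By \eqref{ab} and \eqref{m2}, all error terms except $S''$ contribute $o(\mathsf b(q))$ as $q\to\infty$, for fixed $A$. With \eqref{ratio}, \eqref{m1} and \eqref{m3}, we obtain
\[
q^2\EE[e^{-qD}]\le1-c'\mathsf b(q)+2\sqrt{\mathsf b(q)\mathsf b(Aq)}+o(\mathsf b(q)).
\]
Since $\mathsf b(Aq)\le cA^{-1/2}\mathsf b(q)$, a large $A$ gives the lower bound of the theorem.

For the upper bound take $A=1$. Replacing $q+\mathsf y$ by $q$ in the denominator of \eqref{ratio} changes $q^2\EE[z^{D_n}]$ by at most $\EE[\mathsf y^2e^{a\mathsf y}]+o(1)\le c/q^2$. So \eqref{m1} and \eqref{m2} give $q^2\EE[e^{-qD}]\ge1-c\,\mathsf b(q)$.

Finally, suppose that two of the variables $D$ agree in law up to a factor. The factor must be one, because $q^2\EE[e^{-qD}]\to1$ for both. The exponents $k/2-2$ then coincide.
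\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mom}]
Expanding $H'$ in characters and using dominated convergence, we get
\[
\lim_n\EE[S]=\sum_{\chi\ne0}\frac{Aq}{\psi(\psi+Aq)}\cdot\frac2{q(q+\psi)}.
\]
Since $\EE[\mathsf y^2]\to2/q^2$, the limit in \eqref{m1} equals $\frac2q\sum_{\chi\ne0}(\psi+q)^{-1}(\psi+Aq)^{-1}$. The Cauchy--Schwarz inequality gives \eqref{m1}.

Every erased time is covered by a loop, and $|H_{Aq}|\le\sum_{t\ge1}z^t(P^t+J/n)$ entrywise. Writing $h_t=h_t(z,z)$, we therefore have
\[
\EE[\mathsf y-\mathsf x\mid\zeta]\le c\,\mathsf y\int_0^{\mathsf y}t\,h_t\,dt,\qquad
\EE[S''\mid\zeta]\le c\,\mathsf y\int_0^{\mathsf y}\!\!\int_0^\infty e^{-qt}h_{t+u}\,dt\,du .
\]
As $h_t\le c(1+t^{-k/2})$, this implies \eqref{m2}.

For \eqref{m3}, put $m=T/q$. Let $Q$ consist of the first $m$ vertices of $\LE(X[0,3m])$ if this path has at least $2m$ vertices, and let $Q$ be empty otherwise. Let $N$ be the number of visits to $Q$ during $[4m,5m]$. If $N>0$ and $\zeta\ge5m$, then at least $m$ vertices are erased, so $\mathsf y-\mathsf x\ge1/q$.

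A given time is covered by a loop in $[0,3m]$ with probability at most $c\,\mathsf b(q)$. So for large $q$ and each $u<m$, the following hold together with probability at least $1/2$: the set $Q$ is non-empty, $u$ is not covered, and $X_u$ is within distance $c/\sqrt q$ of $X_{3m}$. Such times $u$ give distinct points of $Q$. The Gaussian lower bound for $h_t$ then gives $\EE N\ge c'm^2q^{k/2}/n\ge c'\mathsf b(q)$. On the other hand, by \eqref{hit1},
\[
\EE[N^2]\le(m+1)\,p_m\,\EE\bigl[\mathcal E_{m+1}(X[0,3m])\bigr]\le c\,\mathsf b(q).
\]
Hence $\PP[N>0]\ge c'\mathsf b(q)$. Since $\PP[\zeta\ge5m]\ge c$, this proves \eqref{m3}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
If $t_{\rm rel}=o(\sqrt n)$, then \eqref{A2} holds with $\TT$ a point, by Proposition~\ref{pr:torus}. Theorem~\ref{thm:gen} then gives convergence to the CRT, with scale factor $\gamma_n\sqrt{n/\alpha_n}$. Otherwise, \eqref{conv} holds along a subsequence with $k\ge1$. If another rescaling converged to the CRT, then $D$ would be a multiple of the corresponding variable for $k=0$. This contradicts Theorem~\ref{thm:dim}.
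\end{proof}

\section{Examples}\label{sec:ex}

We close with discrete tori, for which no subsequence is needed. They provide all the limits in Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:ex}
For $d\ge5$ there are constants $\beta_d,\theta_d>0$ with the following properties, as $m\to\infty$.
\begin{itemize}
\item[(i)] Let $1\le k\le3$ and $G_n=(\ZZ/m\ZZ)^{d-k}\times\ZZ^k/\Lambda_m$, where $n^{-1/4}\Lambda_m$ converges to a lattice $\Lambda$ of rank $k$. Then \eqref{conv} holds with $\beta=\beta_d$ and $\TT=\RR^k/\theta_d\Lambda$.
\item[(ii)] Let $G_n=(\ZZ/m\ZZ)^{d-1}\times\ZZ/L\ZZ$, with $L\ge m$ and $L^3/m^{d-1}\to\lambda\in[0,\infty)$. Then \eqref{conv} holds with $\beta=\beta_d$ and $\TT$ the circle of length $\theta_d\lambda^{1/4}$. The limit is the CRT if and only if $\lambda=0$.
\end{itemize}
\end{theorem}

Every $\Lambda$ occurs in (i). To see this, define $L$ by $L^{4-k}=m^{d-k}\det\Lambda$, and obtain $\Lambda_m$ by rounding a basis of $L\Lambda$.

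\begin{proof}
In both cases write $n=m^{d-k}L^k$, with $k=1$ in (ii). For large $m$ we have $m\le L\le cn^{1/4}$, and $m\le n^{1/d}=o(n^{1/4})$. The eigenvalue of the lazy walk at a frequency $\vartheta\in[-1/2,1/2]^d$ is at most $e^{-c|\vartheta|^2}$, and equals $1-\pi^2|\vartheta|^2/d+O(|\vartheta|^4)$. Summing over frequencies gives
\[
p_t\le c\bigl(t^{-d/2}+m^{k-d}t^{-k/2}+1/n\bigr),
\]
and hence
\begin{equation}\label{tail}
\sum_{M\le t\le a\sqrt n}tp_t\le c(M^{-1/2}+\sqrt a),\qquad M\ge1,\ a\le1.
\end{equation}
In particular \eqref{A1} holds. At times of order $\sqrt n$, frequencies with a non-zero component along the first factor are negligible, because $m^2=o(\sqrt n)$. The remaining ones give \eqref{A2} for the torus $\RR^k/\sqrt{2d}\,\Lambda$, with $\pi$ the rescaled projection on the second factor. In (ii), $\Lambda=\lambda^{1/4}\ZZ$, and the torus is a point if $\lambda=0$.

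It remains to show that $\gamma_n$ and $\alpha_n$ have limits $\gamma$, $\alpha$ that depend only on $d$. The theorem then follows from Theorems~\ref{thm:gen} and \ref{thm:dim}, with $\beta_d=\gamma/\sqrt\alpha$ and $\theta_d=\sqrt{2d}\,\alpha^{1/4}$.

Fix $v\in I_0^\circ$. By \eqref{cut}, except with probability $ce^{-c'N}$, the interval $[v,v+NM]$ contains a time covered by no loop of length at most $M$. By \eqref{tail}, the probability that this interval meets a longer loop inside $I_0$ is at most $cNM^{-1/2}+o(1)$. Outside these events, the line defining $\Gamma_0$ passes through the first such time. Then $\mathbf 1\{v\in\Gamma_0\}$ is a fixed function of the coincidences of the walk within $(N+1)M$ steps of $v$. For large $n$, these coincidences have the same law as on $\ZZ^d$. Letting $M\to\infty$ and then $N\to\infty$ shows that $\gamma_n$ converges, to a limit that depends only on $d$.

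Let $Z$ be the number of pairs $(u,v)\in I_0^\circ\times\Gamma_0$ with $X'_u=X_v$. Then
\[
\alpha_n=\frac1{\delta^2n}\sum_{u,v\in I_0^\circ}\EE\Bigl[\frac{\mathbf 1\{v\in\Gamma_0\}}Z\Bigm|X'_u=X_v\Bigr].
\]
Under the conditioning, $X$ and $X'$ are independent walks through a common point. By \eqref{tail}, the expected number of coincidences $X'_{u+i}=X_{v+j}$ in the block with $|i|+|j|\ge M$ is at most $cM^{-1/2}+o(1)$. So $Z$ is also determined by boundedly many steps near $u$ and $v$, up to an arbitrarily small probability. Hence $\alpha_n$ converges as well, to a limit that depends only on $d$.
\end{proof}

\end{document}
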